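# Truncated arcs: rationality without localization and in positive characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $k$ is a perfect field. We write $\mathcal M$ for the Grothendieck ring of $k$-varieties, $\mathbf L$ for the class of the affine line, and $\mathcal M_{\rm loc}=\mathcal M[\mathbf L^{-1}]$. Imposing $[Y]=[Z]$ whenever some morphism $Y\to Z$ is bijective on geometric points gives the rings $\mathcal M^{\rm uh}$ and $\mathcal M^{\rm uh}_{\rm loc}$ of varieties modulo universal homeomorphisms [N-S]. In characteristic zero these relations already hold in $\mathcal M$.

For a variety $X$, let $\mathcal L(X)$ be its arc space and $\pi_n$ the truncation modulo $t^{n+1}$. The sets $\pi_n(\mathcal L(X))$ are constructible by Greenberg's theorem [G], so one can form

$$P_X(T)=\sum_{n\ge0}[\pi_n(\mathcal L(X))]\,T^n .$$

Denef and Loeser [D-L, Theorem 1.1] proved that in characteristic zero $P_X(T)$ becomes rational once $\mathbf L$ is inverted. This paper concerns both restrictions in their statement.

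Inverting $\mathbf L$ loses information, since $\mathbf L$ is a zero divisor [B]. Our first result avoids the localization, and uses no subtraction.

**Theorem 1.1.** *Suppose $k$ has characteristic zero. Let $X$ be a variety of dimension $d$, and let $A\subset\mathcal L(X)$ be semi-algebraic in the sense of [D-L], for instance $A=\mathcal L(X)$. In $\mathcal M[[T]]$, the series $\sum_n[\pi_n(A)]T^n$ is a finite sum of terms*

$$[Z]\,T^{b_0}\prod_{i=1}^s(1-\mathbf L^{a_i}T^{b_i})^{-1},$$

*where $Z$ is a variety, $b_i\ge1$ and $0\le a_i\le d\,b_i$ for $1\le i\le s$.*

In particular one may set $\mathbf L=0$. The classes of the sets $\pi_n(\mathcal L(X))$ in $\mathcal M/(\mathbf L)$, the ring of stable birational types, therefore satisfy a linear recurrence with integer coefficients. The extensions of [D-L] due to Sebag [S2] and to Cluckers and Loeser [C-L] invert $\mathbf L$. Our proof is related to cell decomposition [P], [C-L] and to Halupczok's description of definable sets through their trees of balls [H]. The difference is that our decomposition is canonical, and so descends modulo $t^{n+1}$.

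The proof in [D-L] uses characteristic zero through Hironaka's theorem and through the quantifier elimination of Pas [P]. No counterpart of Pas's theorem is known in characteristic $p$, even if resolution is granted. Denef and Schoutens [D-S] use resolution to decide existential sentences, which does not give the volume of an existentially defined set. Specialization from characteristic zero requires $p$ to be large in terms of the equations of $X$. We replace Pas's theorem by an argument that works when $p$ is large in terms of $\dim X$ alone. Resolution remains a hypothesis:

**(ER)** For every $r$ and every nonzero $h\in k[x_1,\dots,x_r]$ there is a proper morphism $Y\to\mathbf A^r_k$ from a smooth variety, which is an isomorphism over $h\neq0$, such that the zero locus of $h$ on $Y$ is a strict normal crossings divisor.

**Theorem 1.2.** *Suppose $k$ has characteristic $p>0$ and satisfies (ER). Let $X$ be a variety of dimension $d$, with $p>(d+3)!$. In $\mathcal M^{\rm uh}_{\rm loc}[[T]]$, the series $P_X(T)$ is a polynomial divided by a product of factors $1-\mathbf L^aT^b$, with $a\in\mathbf Z$ and $b\ge1$.*

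For finite $k$ it follows that the numbers of $k$-points of the sets $\pi_n(\mathcal L(X))$ have a rational generating series.

The main step, Theorem 7.1, is unconditional. It expresses $[\pi_n(\mathcal L(X))]$ through volumes of sets defined without quantifiers, and (ER) serves only to sum these volumes. Perry and Schreieder [P-S] sketch a proof of resolution for $p$ large relative to the dimension, and report an anonymous formal proof in every characteristic. We use neither, and we have not checked whether the latter gives (ER).

To prove Theorem 7.1 we attach to a system of inequalities a lattice of forms, which defines a model of projective space with bounded multiplicities. The idea that stability bounds multiplicities by a factorial of the dimension is Mumford's [M]. Optimizing a polynomial over lattices goes back to Kollár [K]. In section 4 we make the lattice canonical, which allows us to integrate over its bases. In section 5 an argument in the style of Ax, Kochen and Ershov shows that these lattices control the solvability of the inequalities. Section 6 contains deferred lemmas, and section 7 proves Theorem 1.2. Theorem 1.1 is proved in section 3.

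## 2. Sets of power series and their volumes

(2.1) Put $\kappa=\bar k$, $\mathcal O=\kappa[[t]]$ and $K=\kappa((t))$. Constructible sets are defined over $k$ and are identified with their $\kappa$-points. Two of them have the same class in $\mathcal M^{\rm uh}$ if there is a bijection between them with constructible graph.

We use Greenberg's theorem in the following form, valid in every characteristic. For each system of polynomials there is an integer $a$ such that, for all $L\ge1$, every zero modulo $t^{aL}$ is congruent modulo $t^L$ to a zero in $\mathcal O$.

For $x\in K^\times$, let ${\rm ac}_R(x)\in\kappa^R$ consist of the first $R$ coefficients of $x$, starting with the leading one. Set ${\rm ac}_R(0)=0$. A subset of $\mathcal O^r\times\mathbf Z^s$ is *elementary* if, for some $R$ and some polynomials $f_1,\dots,f_l$ over $k$, it is a finite boolean combination of

- constructible conditions on the ${\rm ac}_R f_i(x)$, and
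- Presburger conditions on the integer variables and the ${\rm ord}\,f_i(x)$.

A condition involving ${\rm ord}\,0$ counts as false. An integer-valued function is elementary if its graph is.

If $W\subset\mathcal O^r$ is invariant under translation by $t^L\mathcal O^r$ and has constructible image $W/t^L$ in $\kappa^{rL}$, its volume is

$$\mu(W)=[W/t^L]\,\mathbf L^{-rL}\in\mathcal M^{\rm uh}_{\rm loc}.$$

For elementary $W$ the image is constructible, as one sees by substituting polynomials in $t$ with indeterminate coefficients.

**Lemma 2.2.** *Let $P\subset\mathbf Z^s$ be a Presburger set and let $a,b$ be affine functions with integer coefficients. Suppose that $b$ is nonnegative on $P$, with finite fibers. Then $\sum_{\gamma\in P}\mathbf L^{a(\gamma)}T^{b(\gamma)}$ is a finite sum of terms $\mathbf L^{a_0}T^{b_0}\prod_{i\ge1}(1-\mathbf L^{a_i}T^{b_i})^{-1}$, with $b_i\ge1$ for $i\geq1$. If $a\ge0$ on $P$, all the $a_i$ are nonnegative.*

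*Proof.* By [E-S], $P$ is a finite disjoint union of sets $\gamma_0+\mathbf N\gamma_1+\dots+\mathbf N\gamma_l$ with $\gamma_1,\dots,\gamma_l$ linearly independent. Sum the geometric series. ∎

Call an elementary set $W\subset\mathcal O^r\times\mathbf Z^2$, with fibers $W_{n,\rho}$, *admissible* if there is a $j\ge1$ with the following property: $W_{n,\rho}$ is empty unless $n\ge1$ and $0\le\rho\le jn$, and it is invariant under translation by $t^{jn}\mathcal O^r$.

**Proposition 2.3.** *Assume (ER). If $W$ is admissible, then $\sum_{n,\rho}\mu(W_{n,\rho})\mathbf L^\rho T^n$ has the form stated in Theorem 1.2.*

*Proof.* We follow [D-L, 2.8 and 5.1′]. Let $f_1,\dots,f_l$ and $R$ occur in the definition of $W$. By Greenberg's theorem there is an $a\ge2$ such that, for every $J$ and $L\geq1$, a zero of $(f_i)_{i\in J}$ modulo $t^{aL}$ is congruent modulo $t^{L+R}$ to a true zero. Put $L_h=a^hjn$.

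Given $x$, let $h\le l$ be least such that no ${\rm ord}\,f_i(x)$ lies in $[L_h,L_{h+1})$. Let $J=\{i:{\rm ord}\,f_i(x)\ge L_{h+1}\}$, and take a zero $x'$ of $(f_i)_{i\in J}$ with $x'\equiv x \bmod t^{L_h+R}$. Then $x\in W_{n,\rho}$ if and only if $x'\in W_{n,\rho}$. For $i\notin J$, the values of ${\rm ord}\,f_i$ and ${\rm ac}_Rf_i$ at $x$ and $x'$ agree.

So the part of $W_{n,\rho}$ with given $(h,J)$ is defined by the inequalities ${\rm ord}\,f_i\ge L_{h+1}$ for $i\in J$, together with an elementary condition on the other $f_i$ that bounds their orders by $L_h$. Apply inclusion and exclusion to these inequalities. This reduces us to the case where every $f_i$ that occurs has order $O(n)$ on $W_{n,\rho}$.

Apply (ER) to $\prod f_i$. We use the change of variables formula for birational morphisms of smooth varieties: where the jacobian has order $e$, volumes are multiplied by $\mathbf L^{-e}$. It holds over perfect fields [S1], by the same proof as in [D-L, 3.4].

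Cut $Y$ into locally closed pieces, each lying in an open set with étale coordinates in which the $f_i$ and the jacobian are units times monomials. Let $z_1,\dots,z_s$ be the coordinates dividing $\prod f_i$. On the arcs with origin in one piece and ${\rm ord}\,z_i=\gamma_i$, the orders of the $f_i$ and of the jacobian are linear in $\gamma$. The ${\rm ac}_Rf_i$ are functions of the $R$-jet and of the ${\rm ac}_Rz_i$. Once the numbers $\min(\gamma_i,R+1)$ are fixed, a constructible condition on these data defines a set of volume $u\mathbf L^{-\sum\gamma_i}$, with $u$ independent of $\gamma$. Only finitely many $(\gamma,\rho)$ occur for each $n$, so Lemma 2.2 applies. ∎

## 3. Proof of Theorem 1.1

(3.1) In this section $k$ has characteristic zero. Definability refers to the structure $(K,\kappa,\mathbf Z;{\rm ord},{\rm ac}_1)$ with constants from $k$. By Pas's theorem [P], every definable set of points $(x,u,\gamma)\in K^N\times\kappa^r\times\mathbf Z^s$ is a finite boolean combination of constructible conditions on $({\rm ac}_1f_i(x),u)$ and Presburger conditions on $({\rm ord}\,f_i(x),\gamma)$, for certain polynomials $f_i$. We call the sets $\kappa^r\times\mathbf Z^s$ *auxiliary*.

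Every definable family $(\Psi_\lambda)$ of subsets of an auxiliary set has a *code*: a definable map to an auxiliary set that takes the same value at $\lambda$ and $\lambda'$ exactly when $\Psi_\lambda=\Psi_{\lambda'}$. Indeed, $\Psi_\lambda$ is uniquely a union of boundedly many products $Z_l\times P_l$, with the $Z_l\subset\kappa^r$ distinct and the $P_l$ a partition of $\mathbf Z^s$. Order the $P_l$ by their least elements for a definable well-ordering of $\mathbf Z^s$. The $Z_l$ and $P_l$ run through constructible and Presburger families. Such families have codes, because algebraically closed fields and Presburger arithmetic eliminate imaginaries.

A *ball of radius $\rho$* is a coset of $t^\rho\mathcal O$ in $\mathcal O$.

**Lemma 3.2.** *Let $(\psi_\lambda)$ be a definable family of locally constant maps from $\mathcal O$ to an auxiliary set. There is a definable family $(\chi_\lambda)$ of such maps with the following properties.*

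*(a) The fibers of $\chi_\lambda$ are the maximal balls on which $\psi_\lambda$ is constant.*

*(b) The value $\chi_\lambda(x)$ determines $\psi_\lambda(x)$ and the radius of the fiber, independently of $\lambda$.*

*(c) If $\psi_\lambda=\psi_{\lambda'}$, then $\chi_\lambda=\chi_{\lambda'}$.*

*Proof.* Drop $\lambda$ from the notation. For $j\in\mathbf N$ and $u\in\kappa$, let $\psi_{x,j}(u)$ be the value of $\psi$ on the ball $x+ut^j+t^{j+1}\mathcal O$ if $\psi$ is constant there, and a new symbol $*$ otherwise. These balls are uniformly definable. Let $\chi(x)$ be a code for the graph of $(j,u)\mapsto\psi_{x,j}(u)$. Then (c) holds.

By Pas's theorem, $\psi$ factors through the orders and leading coefficients of finitely many nonzero polynomials over $K$. For fixed $x$ and $j$, these are constant on all but finitely many of the above balls. So $\psi_{x,j}$ takes the value $*$ finitely often. Hence $\psi_{x,j}$ is constant if and only if $\psi$ is constant on $x+t^j\mathcal O$. This gives (b).

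Clearly $\chi$ is constant on each maximal ball. Let $x,x'$ lie in different maximal balls, and put $j={\rm ord}(x-x')$. Then $\psi_{x,j}$ is not constant, and $\psi_{x',j}$ is its translate by a nonzero element of $\kappa$. If these two functions were equal, every nonempty fiber would be infinite, as the characteristic is zero, and hence cofinite. The function would then be constant. So $\chi(x)\ne\chi(x')$. ∎

(3.3) *Proof of Theorem 1.1.* Partitioning the arcs by their origins, we may assume $X\subset\mathbf A^N$. The sets $B_n=A(\kappa)+t^{n+1}\mathcal O^N$ form a definable family, and $B_n/t^{n+1}=\pi_n(A)$.

We construct definable maps $\psi_i,\chi_i$ on $\mathcal O^i\times\mathbf N$ by descending induction on $i$. Let $\psi_N$ be the characteristic function of the family $(B_n)$. Given $\psi_i$, obtain $\chi_i$ by applying Lemma 3.2 in the variable $x_i$. Then let $\psi_{i-1}(x',n)$ be a code for the set $\chi_i(x',\mathcal O,n)$. By (a) and (c), all these maps depend only on $n$ and on $x$ modulo $t^{n+1}$.

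Let $\chi=(\chi_1,\dots,\chi_N,\rho_1,\dots,\rho_N,n)$, where $\rho_i\le n+1$ is the radius determined by $\chi_i$. Let $\Xi$ be the image of the family $(B_n)$ under $\chi$, and fix $\xi\in\Xi$. By (b), the fiber of $\chi$ over $\xi$ lies in $B_n$.

If $\chi_{i-1}(x',n)=\xi_{i-1}$, then (b) determines $\psi_{i-1}(x',n)$, so $\xi_i$ is a value of $\chi_i(x',\cdot,n)$. Thus, on the fiber over $\xi$, the coordinate $x_i$ runs through exactly one ball of radius $\rho_i$ once $x_1,\dots,x_{i-1}$ are chosen. The coefficients of $t^j$ in $x_i$, for $\rho_i\le j\le n$, therefore map this fiber modulo $t^{n+1}$ bijectively onto $\kappa^{a}$, where $a=\sum_i(n+1-\rho_i)$.

Fix $n$, and substitute polynomials of degree at most $n$ in a quantifier-free description of $\chi$. This shows that $\chi$ is constructible on $B_n/t^{n+1}$, and that its integer coordinates take finitely many values there. Write $\Xi=\coprod_l Z_l\times P_l$, with the $Z_l$ nonempty and constructible and the $P_l$ Presburger. The constructible bijections just found give

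$$\sum_n[\pi_n(A)]T^n=\sum_l[Z_l]\sum_{\gamma\in P_l}\mathbf L^{a(\gamma)}T^{n(\gamma)}\qquad\text{in }\mathcal M[[T]].$$

Apply Lemma 2.2. All identities used come from partitions and bijections, so they respect dimensions. Since $\dim\pi_n(A)\le(n+1)d$ by [D-L, Lemma 4.3], every factor satisfies $a_i\le db_i$. ∎

*Remark.* Apart from the bound on $a_i$, we used only that $(B_n)$ is definable and that $B_n$ is invariant under $t^{n+1}\mathcal O^N$. So the generating series of the jet schemes of $X$ is also rational over $\mathcal M$.

## 4. Lattices of forms

From now on the characteristic is $p>0$.

(4.1) Fix $m,e\ge1$ and $r\ge0$, and put $C=(m+2)!$. Let $V$ be the $\mathbf F_p$-space of forms of degree $\nu=(r+1)e$ on $\mathbf P^m$. The letter $f$ denotes a tuple $(f_0,\dots,f_r)$ of forms of degree $e$.

Over a valued field $(L,v)$, a *lattice* $\Lambda$ is the $\mathcal O_L$-span of a basis of $V\otimes L$. If $H$ is a polynomial function of several vectors of $V\otimes L$, let $v_\Lambda(H)$ be the least valuation of its coefficients in a basis of $\Lambda$. Over $K$ we put $\Lambda_0=V\otimes\mathcal O$ and write $l(\Lambda)$ for the colength of a lattice $\Lambda\subset\Lambda_0$.

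For a polynomial $D$ on $V^m$, set

$$H_1=D(g_1,\dots,g_m)\,{\rm Res}(f_0\cdots f_r,g_1,\dots,g_m),\qquad H_2={\rm Res}(g_1,\dots,g_{m+1}),\qquad H_f=H_1H_2 .$$

The next lemma is proved in section 6, with $D$ a discriminant.

**Lemma 4.1.** *Over $\mathbf F_p$ there are a polynomial $D$, semi-invariant under ${\rm GL}_m$, and a nonzero homogeneous polynomial $\Delta$ in the coefficients of $f$, such that the following hold.*

*(a) If $H_1(g_1,\dots,g_m)$ is invertible in a ring $A$, then the zero scheme of $g_1,\dots,g_m$ in $\mathbf P^m_A$ is finite étale over $A$, and no $f_i$ vanishes at any of its points.*

*(b) For $f$ over $\mathcal O$ and every lattice $\Lambda\subset\Lambda_0$,*
$$v_\Lambda(H_f)\le(C-1)\,l(\Lambda)+{\rm ord}\,\Delta(f).$$

(4.2) Suppose the value group of $L$ has a least positive element $1=v(\varpi)$. For a linear surjection $\zeta:\Lambda\to\mathcal O_L$, put $\Lambda_\zeta=\zeta^{-1}(\varpi\mathcal O_L)$. We call $\Lambda$ *good for $f$* if $H_f\ne0$ and

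$$v_{\Lambda_\zeta}(H_f)\le v_\Lambda(H_f)+C\quad\text{for all }\zeta .$$

Divide $H_f$ by a coefficient of least valuation. The failure of goodness then means that one of finitely many systems of polynomial congruences modulo $\varpi^{C+1}$, in the coordinates of $\zeta$, is solvable.

**Proposition 4.2.** *There is an integer $R$, and for each $f$ over $\mathcal O$ with $\Delta(f)\ne0$ a lattice $\Lambda^+(f)\subset\Lambda_0$, such that:*

*(a) $l(\Lambda^+(f))\le{\rm ord}\,\Delta(f)$;*

*(b) some lattice between $t^R\Lambda^+(f)$ and $\Lambda^+(f)$ is good for $f$;*

*(c) $\Lambda^+(f')=\Lambda^+(f)$ whenever ${\rm ord}(f'-f)>C\,{\rm ord}\,\Delta(f)$;*

*(d) the set of pairs $(f,g)$, where $\Delta(f)\neq0$ and $g$ is a matrix with $g\Lambda_0=\Lambda^+(f)$, is elementary.*

*Proof.* Let $\phi_0(\Lambda)=v_\Lambda(H_f)-C\,l(\Lambda)$. For $1\le i\le\dim V$, let $\phi_i(\Lambda)$ be the least order of an $i\times i$ minor of a basis matrix of $\Lambda$. Order the vectors $\Phi=(\phi_0,\phi_1,\dots)$ lexicographically.

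We have $\phi_0(\Lambda_0)\ge0$ and, by Lemma 4.1, $\phi_0(\Lambda)\le{\rm ord}\,\Delta(f)-l(\Lambda)$. So $\Phi$ attains a maximum on the sublattices of $\Lambda_0$, and every maximizer has colength at most ${\rm ord}\,\Delta(f)$. Comparison with the $\Lambda_\zeta$ shows that maximizers are good. Define $\Lambda^+(f)$ to be the sum of all maximizers. Then (a) holds. So does (c), since $v_\Lambda(H_f)\le C\,{\rm ord}\,\Delta(f)$ whenever $l(\Lambda)\le{\rm ord}\,\Delta(f)$.

Say that $\Lambda,\Lambda'$ are *$R$-close* if $t^R\Lambda\subset\Lambda'\subset t^{-R}\Lambda$. We claim that for some $R$ independent of $f$:

1. a sublattice of $\Lambda_0$ which maximizes $\Phi$ among the sublattices $R$-close to it is a maximizer;
2. any two maximizers are $R$-close.

We use Graver's method of test sets [Gr]. Any two lattices belong to a family $\Lambda(w)=\bigoplus t^{w_j}\mathcal O e_j$, for a suitable basis $(e_j)$. On such a family each $\phi_i$ has the form $\min_{a\in S}(c_a+a\cdot w)$, with $c_a\in\mathbf Z\cup\{\infty\}$. Here $S$ is a finite set of integer vectors, independent of $f$ and of the basis. The condition $\Lambda(w)\subset\Lambda_0$ is a lower bound on each $w_j$.

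The hyperplanes $w_j=0$ and $(a-a')\cdot w=0$, for $a\neq a'$ in $S$, define finitely many closed rational cones. Fix a finite set $\mathcal G$ of nonzero vectors containing generators for the integer points of each cone. If $z,z'$ lie in one cone, then

$$\phi_i(w)+\phi_i(w+z+z')\le\phi_i(w+z)+\phi_i(w+z').\tag{4.2.1}$$

To see this, let $a$ and $a'$ realize the minima at $w+z$ and $w+z'$. If $a-a'$ is nonnegative on the cone, estimate the left side using $a$ at $w$ and $a'$ at $w+z+z'$. Otherwise exchange their roles.

Take two sublattices $\Lambda(w)$ and $\Lambda(w+z)$ of $\Lambda_0$. Write $z=\sum z_h$, with the $z_h\in\mathcal G$ in one cone. Every partial sum also gives a sublattice of $\Lambda_0$. By (4.2.1),

$$\Phi(w+z)-\Phi(w)\le\sum_h\bigl(\Phi(w+z_h)-\Phi(w)\bigr),$$

which proves claim 1.

If both lattices are maximizers, (4.2.1) shows that every partial sum gives a maximizer. All maximizers have the same elementary divisors, so they lie on one sphere about $\Lambda_0$ in the extended Bruhat–Tits building. By the inequality of nonpositive curvature [B-T, 3.2], this sphere cannot contain $\Lambda(w)$, $\Lambda(w+z_h)$ and $\Lambda(w+2z_h)$. So the $z_h$ are distinct and $z$ is bounded. This proves claim 2, and with it (b).

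By claim 2, $g\Lambda_0=\Lambda^+(f)$ if and only if $\det g\neq0$ and $g\Lambda_0$ is the sum of the maximizers $R$-close to it. By claim 1 this can be tested on the lattices $gh\Lambda_0$ that are $2R$-close to $g\Lambda_0$. We may let $h$ run through a constructible set of matrices of Laurent polynomials of bounded degree.

The test involves the differences $\Phi(gh\Lambda_0)-\Phi(g\Lambda_0)$ and the conditions $\phi_1(gh\Lambda_0)\ge0$. These differences are bounded. They are constructible functions of $h$ and of bounded truncations of $H_f\circ g$ and the $\bigwedge^ig$, each divided by the largest possible power of $t$. After a Presburger case distinction, these truncations are given by the maps ${\rm ac}_{R'}$ of the coefficients, for a fixed $R'$. Chevalley's theorem eliminates the quantifiers over $h$, which proves (d). ∎

## 5. Inequalities in valued fields

(5.1) A *marked field* is a valued field $F$ of characteristic $p$ with two elements $\varpi,c$, subject to three conditions:

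- the value group $\Gamma_F$ is a model of Presburger arithmetic;
- $v(\varpi)=1$ is its least positive element;
- the multiples of $v(c)>0$ are cofinal.

A marked extension is a marked field containing $F$, with the same $\varpi$ and $c$. Write $\tilde F$ for the strict henselization of $F$, and $\tilde\kappa$ for its residue field. We call $F$ *closed* if its residue field is perfect and if, for all $m,e,r$, every $f$ over $F$ with $\Delta(f)\ne0$ has a good lattice over $\tilde F$.

Let $F$ be closed, let $M$ be a marked extension of $\tilde F$, and let $F^*$ be an $|M|^+$-saturated ultrapower of $\tilde F$. For a subfield $E\subset M$, an embedding of valued fields $\iota:E\to F^*$ is *pure* if $v(x)$ and $v(\iota x)$ have the same remainder modulo every positive integer, for all $x\in E^\times$. By Presburger's quantifier elimination, $\iota$ then preserves the Presburger types of tuples of valuations. We write $x\sim x'$ for $v(x-x')>v(x)$.

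**Proposition 5.2.** *Let $y_1,\dots,y_m\in M$ be algebraically independent over $F$, with $p>(m+2)!$. Then $\tilde F(y_1,\dots,y_m)$ has a pure embedding into $F^*$ over $\tilde F$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. We may assume $M$ strictly henselian. Put $y=(1:y_1:\dots:y_m)$.

*Step 1: reductions.* It is enough to prove the following.

(∗) For nonzero forms $f_0,\dots,f_r$ over $F$ of one degree $e\geq1$, there is a $y'\in\mathbf P^m(F^*)$ such that the tuples $(v((f_i/f_0)(y)))_i$ and $(v((f_i/f_0)(y')))_i$ have the same Presburger type over $\Gamma_F$.

Indeed, saturation then gives a pure embedding of $F(y)$ over $F$. It extends to the strict henselization of $F(y)$, which has the same value group, and there it induces an automorphism of $\tilde F$. We undo this automorphism by its ultrapower.

In (∗) we may assume that the $f_i$ are integral and include the $e$-th powers of the coordinates. Use primitive coordinates for points, and choose $j$ with $v(f_i(y))<jv(c)$ for all $i$. As $\mathcal O_F$ is infinite, there is an $f'\equiv f\bmod c^j$ with $\Delta(f')\ne0$. If $y'$ satisfies (∗) for $f'$, then the $v(f'_i(y'))$ have minimum $0$ and so are all less than $jv(c)$. Hence $y'$ satisfies (∗) for $f$. We may therefore assume $\Delta(f)\ne0$.

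*Step 2: a projection of small local degree.* Let $\Lambda$ be a good lattice for $f$ over $\tilde F$. It remains good over $M$. For by Cohen's theorem, the rings $\mathcal O_{\tilde F}/\varpi^{C+1}$ and $\mathcal O_M/\varpi^{C+1}$ are compatibly truncated polynomial rings over the residue fields. Since $\tilde\kappa$ is algebraically closed, the Nullstellensatz applies to the congruences of (4.2).

Choose a basis $z_0,\dots,z_N$ of $\Lambda$ with $\zeta_j=z_j(y)/z_0(y)\in\mathcal O_M$. Then $\Lambda_\zeta$ has the basis $\varpi z_0$, $z_j-\zeta_jz_0$ $(j\geq1)$. Scale $H_1$ and $H_2$ so that $v_\Lambda(H_1)=v_\Lambda(H_2)=0$. By goodness, $v_{\Lambda_\zeta}(H_1)$ and $v_{\Lambda_\zeta}(H_2)$ are at most $C$.

For $1\le i\le m+1$, write a variable element of $\Lambda_\zeta$ as

$$g_i=\ell_i-(s_i+\varpi\sigma_i)z_0,\qquad \ell_i=\sum_{j\ge1}u_{ij}z_j,\qquad s_i=\sum_{j\ge1}u_{ij}\zeta_j .$$

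By the *reduction* of a nonzero polynomial we mean its residue after division by a coefficient of least valuation. In $H_1(g)$ and $H_2(g)$, a term of degree $a$ in the $\sigma_i$ has valuation at least $a$. So both reductions have degree at most $C$ in the $\sigma_i$.

These reductions are semi-invariant under ${\rm GL}_m$ and ${\rm GL}_{m+1}$ respectively. Hence the first does not vanish identically on $\sigma_1=\dots=\sigma_{m-1}=0$, and the second does not vanish identically on $\sigma_1=\dots=\sigma_m=0$. Fix $u_{ij}\in\mathcal O_{\tilde F}$ with sufficiently general residues, and set $\sigma_1=\dots=\sigma_{m-1}=0$. We obtain:

(i) $H_1(g)$ is a nonzero polynomial in $\sigma_m$, whose reduction has degree at most $C$.

(ii) The reduction of $H_2(g)$ has degree at most $C$ in $(\sigma_m,\sigma_{m+1})$, and it does not vanish identically on $\sigma_m=0$.

(iii) If $h\le m$ is the transcendence degree of $\tilde\kappa(\bar\zeta)/\tilde\kappa$, then $\bar s_1,\dots,\bar s_h$ is a separating transcendence basis.

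By (ii), the forms $\ell_i-s_iz_0$ with $i\le m$ have finitely many common zeros. One of these is $y$. So $s_1,\dots,s_m$ are algebraically independent over $\tilde F$. It follows that $H_1(g)\ne0$ at $\sigma_m=0$.

*Step 3: a large subfield.* By induction, $\tilde F(s_1,\dots,s_{m-1})$ has a pure embedding. If $h=m$, extend it to $s_m$, whose residue is transcendental. Then extend it to a maximal pure embedding of a subfield $E\subset M$, and identify $E$ with its image.

A pure embedding extends to each of the following:

- the strict henselization;
- an element with transcendental residue, by saturation;
- an element whose valuation has infinite order modulo $\Gamma_E$, by realizing the Presburger type of that valuation in $F^*$;
- a root $x^{1/\ell}$, where $\ell\ne p$ is prime and $v(x)\in\ell\Gamma_M\setminus\ell\Gamma_E$, because $x$ is an $\ell$-th power in both $M$ and $F^*$.

So $E$ is strictly henselian, the residue extension of $M/E$ is purely inseparable, and $\Gamma_M/\Gamma_E$ is a $p$-group. Thus $M^{\rm perf}$ is an immediate extension of $E'=E^{\rm perf}$.

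By (iii) there are $b_m,b_{m+1}\in\mathcal O_E$ with the same residues as $s_m,s_{m+1}$. Introduce variables $\sigma,\sigma'$ by

$$s_m+\varpi\sigma_m=b_m+\varpi\sigma,\qquad s_{m+1}+\varpi\sigma_{m+1}=b_{m+1}+\varpi\sigma' .$$

Then $H_1(g)$ and $H_2(g)$ become polynomials $\delta(\sigma)$ and $G(\sigma,\sigma')$ over $E$. The point $y$ corresponds to integral values $\sigma=\eta$ and $\sigma'=\eta'$, and $\delta(\eta)\ne0$.

*Step 4: a disc without roots.* We claim that some $\alpha\in\mathcal O_E$ satisfies $v(\eta-\alpha)\ge v(\eta-\beta)$ for all roots $\beta$ of $\delta$. If no root is integral, take $\alpha=0$. Otherwise let $\beta$ be a root closest to $\eta$. By (i) its degree over $E$ is at most $C<p$, so we can take for $\alpha$ the mean of its conjugates.

Suppose $v(\eta-\beta)>v(\eta-\alpha)$. Then $\beta-\alpha\sim\eta-\alpha\sim b$ for some nonzero $b\in E'$. The same relation holds for every conjugate of $\beta$, and averaging gives $b\sim0$, which is absurd. This proves the claim. Adding a high power of $c$ to $\alpha$ if necessary, we may assume $\alpha\ne\eta$.

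Choose $b\in E'$ with $\eta-\alpha\sim b$, and a power $q$ of $p$ with $b^q\in E$. The valuation of $b^q$ is divisible by $q$ in $\Gamma_M$, hence in $\Gamma_{F^*}$. The residue field of $F^*$ is perfect, so there is an $\eta^*\in F^*$ with $\eta^*-\alpha\sim b$.

Write $\sigma=\alpha+b(1+\xi)$. Let $B$ be the henselization of $\mathcal O_{E'}[\xi]$ at the origin of the closed fiber, and put $A=B\otimes_{\mathcal O_{E'}} E'$. By the choice of $\alpha$, the element $\delta(\sigma)$ is invertible in $A$. The substitutions $\sigma=\eta$ and $\sigma=\eta^*$ define local homomorphisms from $B$ to the valuation rings of $M^{\rm perf}$ and $(F^*)^{\rm perf}$.

*Step 5: a section.* By Lemma 4.1(a), the zero scheme $Z\subset\mathbf P^m_A$ of $g_1,\dots,g_m$ is finite étale over $A$ and avoids the zeros of the $f_i$. Let $Z_1$ be the connected component containing $y$. It is integral, because $A$ is a normal domain. We show that its degree is at most $C$.

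By (ii) and Hensel's lemma, a scalar multiple of $G$ factors in $B[\sigma']$ as $G_1G_2$. Here $G_1$ is monic of degree at most $C$, and $G_2$ is congruent to $1$ modulo the maximal ideal of $B$. Consider the rational function

$$\theta=(\ell_{m+1}/z_0-b_{m+1})/\varpi$$

on $Z_1$. By Poisson's product formula for the resultant, the characteristic polynomial of $\theta$ over ${\rm Frac}\,B$ divides $G$. This characteristic polynomial is a power of an irreducible polynomial. It is prime to $G_2$, since $\theta(y)=\eta'$ is integral and so $G_2(\theta)$ takes a unit value at $y$. Hence it divides $G_1$, and $\deg Z_1\le C<p$.

By Lemma 6.3(a), $Z_1={\rm Spec}(A\otimes_{E'} E_1)$ for an extension $E_1/E'$ of degree less than $p$. The point $y$ embeds $E_1$ in $M^{\rm perf}$, so $E_1/E'$ is immediate. By Ostrowski's lemma its degree is a power of $p$, so $E_1=E'$. Thus $Z_1$ is a section.

On this section the $f_i/f_0$ are units of $A$. By Lemma 6.3(b), each has the same valuation $\gamma_i\in\Gamma_{E'}$ at $\eta$ and at $\eta^*$. Let $y'$ be the value of the section at $\eta^*$. It is a point over $(F^*)^{\rm perf}$ of an étale $F^*$-scheme, so it is defined over $F^*$. A $p$-power multiple of $(\gamma_i)$ has its entries in $\Gamma_E$, so purity gives (∗). ∎

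**Corollary 5.3.** *Let $F$ be closed, and let $k_0\subset\mathcal O_F$ be a perfect field. Let $X\subset\mathbf A^N_{k_0}$ be closed of dimension $d$, with $p>(d+3)!$, and let $a\in\mathcal O_F^N$. If $X$ has a point $x\equiv a\bmod c$ over a marked extension $M$ of $\tilde F$, then it has one over $\tilde F$.*

*Proof.* Write $k_0(x)=k_0(y_1,\dots,y_m)$, where $m\le d+1$, the $y_i$ are integral, and $y_1,\dots,y_{m-1}$ is a separating transcendence basis. Let $G$ be the irreducible relation among the $y_i$, and write $x_l=\varphi_l(y)/h(y)$ with polynomials over $k_0$. Then $\varphi/h$ maps $\{G=0,\ h\ne0\}$ into $X$. For large $j$, the point $y$ satisfies

$$v(y_i)\ge0,\qquad v(h\,\partial G/\partial y_m)\le jv(c),\qquad v(G)\ge(3j+1)v(c),\qquad v(\varphi_l-a_lh)\ge v(ch).$$

Add to the $y_i$ a high power of $c$ times new variables, endowed with the Gauss valuation. This makes them algebraically independent and preserves the inequalities. By Proposition 5.2 the inequalities have a solution in $F^*$, hence in $\tilde F$. Hensel's lemma gives a zero of $G$ congruent to that solution modulo $c^{2j+1}$. Its image under $\varphi/h$ is the required point. ∎

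## 6. Some lemmas

We now prove the statements that were deferred in sections 4 and 5.

(6.1) Let $H$ be a polynomial over $\kappa$ in several vectors of a finite-dimensional space $V$. Call $H$ *$a$-bounded* if $v_\Lambda(H)\le a\,l(\Lambda)$ for all lattices $\Lambda\subset\Lambda_0$. The determinant is $1$-bounded, and the bounds add under products.

**Lemma 6.1.** *(a) Among the polynomials of bounded degree, those that are not $a$-bounded form a closed ${\rm GL}(V)$-stable cone.*

*(b) Fix coordinates on $V$ and a finite family of sets $I$ of coordinates, such that each coordinate occurs at most $a'$ times. If each $H_I$ is $a$-bounded on the quotient $\kappa^I$, then $\prod H_I$ is $aa'$-bounded on $V$.*

*(c) Let $H_\lambda$ be a family over $\mathbf F_p$ that is polynomial and homogeneous in $\lambda$, with an $a$-bounded member over $\kappa$. Then there is a nonzero homogeneous $\Delta\in\mathbf F_p[\lambda]$ such that $v_\Lambda(H_\lambda)\le a\,l(\Lambda)+{\rm ord}\,\Delta(\lambda)$ for all $\lambda$ over $\mathcal O$ and all $\Lambda\subset\Lambda_0$.*

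*Proof.* Every $\Lambda$ has the form $g\,{\rm diag}(t^{w_j})\Lambda_0$, with $g\in{\rm GL}(\Lambda_0)$ and $w_j\ge0$. Let $\Sigma_w$ be the span of the monomials of $w$-weight greater than $a\sum w_j$. Reducing $g$ modulo $t$, we see that $H$ fails to be $a$-bounded exactly when it lies in some ${\rm GL}(V)\Sigma_w$. In bounded degree there are only finitely many spaces $\Sigma_w$, and each is stable under a parabolic subgroup. This proves (a).

For (b), take a triangular basis of $\Lambda$, with diagonal entries of orders $d_j$. The image of $\Lambda$ in $\mathcal O^I$ has colength at most $\sum_{j\in I}d_j$. Now sum over $I$.

For (c), use (a) to choose $\Delta\neq0$ vanishing at every $\lambda$ for which $H_\lambda$ is not $a$-bounded. For each $w$, consider the ideal of $\mathbf F_p[\lambda][{\rm GL}(V)]$ generated by the coefficients of $H_\lambda\circ g$ at the monomials outside $\Sigma_w$. By the Nullstellensatz, some power of $\Delta$ lies in all these finitely many ideals. Replace $\Delta$ by that power. ∎

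(6.2) *Proof of Lemma 4.1.* Index the monomials of $V$ by the integer points of the simplex $0\le b_1\le\dots\le b_m\le\nu$. The hyperplanes $b_i\in\mathbf Z$ and $b_i-b_j\in\mathbf Z$ give a regular unimodular triangulation, in which each vertex lies in at most $(m+1)!$ maximal simplices.

By [St, Chapter 8], a one-parameter group of diagonal matrices degenerates the Veronese variety to the reduced union $Y_0$ of the coordinate spaces $\mathbf P^I$, where $I$ runs over the maximal simplices. Call this flat family $\mathcal Y\to\mathbf A^1$. The scheme $Y_0$ is Cohen–Macaulay by Reisner's criterion, because the complex is a ball. For a set $I$ of coordinates, write $[I]$ for the corresponding maximal minor of the vectors $g_i$.

*The resultant.* It is the Chow form of the Veronese variety, so it degenerates to $\prod_I[I]$, as in [K-S-Z]. By Lemma 6.1(a) and (b), it is $(m+1)!$-bounded.

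*The discriminant.* Let $U\subset V^m\times\mathbf A^1$ be the open set over which the linear section $g_1=\dots=g_m=0$ of $\mathcal Y_\epsilon$ is finite. The incidence scheme is a vector bundle over $\mathcal Y$, so it is Cohen–Macaulay. It has the dimension of $U$, so it is finite and flat over $U$.

In the fiber $\epsilon=0$, the complement of $U$ has codimension at least two. Over that fiber of $U$ the scheme is the union of one section for each $I$. It is étale off the divisors $[J]=0$, where $J$ runs over the interior facets. At a general point of such a divisor exactly two sections meet, and by Cramer's rule they meet along the reduced divisor. So the discriminant at $\epsilon=0$ is $\prod_J[J]^2$. Each vertex occurs at most $m(m+1)!$ times in this product.

Let $D(g,\epsilon)$ be an equation for the closure of the discriminant divisor of $U$, and put $D=D(\cdot,1)$. For $\epsilon\ne0$, the polynomial $D(\cdot,\epsilon)$ is a scalar multiple of a ${\rm GL}(V)$-translate of $D$. By Lemma 6.1(a) and (b), $D$ is $m(m+1)!$-bounded. It is semi-invariant under ${\rm GL}_m$ because its divisor is invariant. If ${\rm Res}(f_0\cdots f_r,g)\ne0$, the linear section avoids a hypersurface and is therefore finite. This gives Lemma 4.1(a).

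*The remaining factor.* Take linear forms $\lambda_1,\dots,\lambda_{\nu+m}$ in general position. Use as coordinates on $V$ the values at the points where $m$ of them vanish. This is the Chung–Yao interpolation [C-Y], whose dual basis consists, up to scalars, of the products of $\nu$ of the forms. Restriction to the hyperplane $\lambda_j=0$ is then a coordinate projection, and each coordinate occurs in $m$ of these projections.

Choose $f$ with $f_0\cdots f_r=\lambda_1\cdots\lambda_\nu$. Then ${\rm Res}(f_0\cdots f_r,g)$ is the product of the resultants of the $g_i$ on $\nu$ of these hyperplanes. Each factor is $m!$-bounded, so the product is $m\cdot m!$-bounded.

Since

$$(m+1)!+m(m+1)!+m\cdot m!=(m+2)!-m!\le C-1,$$

the polynomial $H_f$ is $(C-1)$-bounded for this $f$. Lemma 6.1(c) now gives Lemma 4.1(b). ∎

**Lemma 6.3.** *Let $E$ be a perfect, strictly henselian valued field of characteristic $p$. Let $B$ be the henselization of $\mathcal O_E[\xi]$ at the origin of the closed fiber, and let $A=B\otimes_{\mathcal O_E} E$.*

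*(a) Every finite étale $A$-algebra of degree less than $p$ comes from an étale $E$-algebra.*

*(b) $A^\times=E^\times B^\times$.*

*Proof.* Smooth morphisms are locally $1$-aspherical away from the residue characteristics [SGA 4, XV, 2.1]. Here this says that ${\rm Spec}(A\otimes_E\bar E)$ is connected and has no nontrivial torsor under a finite group of order prime to $p$. So a cover of degree less than $p$ splits over $\bar E$, and Galois descent gives (a).

For (b), let $\mathfrak m$ be the maximal ideal of $\mathcal O_E$. The ring $B_{\mathfrak mB}$ is ind-étale over the Gauss valuation ring, so it is a valuation ring with value group $\Gamma_E$. Multiplying $h\in A^\times$ by a constant, we may assume that $h$ is a unit of this ring. Then $h=x/a=x'/s$, with $x,x'\in B$, $0\neq a\in\mathcal O_E$ and $s\in B\setminus\mathfrak mB$. The element $s$ is a nonzerodivisor on the closed fiber, hence on $B/aB$ by [EGA IV, 11.3.7]. So $h\in B$, and likewise $h^{-1}\in B$. ∎

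## 7. Proof of Theorem 1.2

The following statement does not assume (ER).

**Theorem 7.1.** *Let $X\subset\mathbf A^N_k$ be a closed subvariety of dimension $d$, with $p>(d+3)!$. There is an admissible set $W$ such that, for all $n\ge1$,*

$$[\pi_{n-1}(\mathcal L(X))]=\mathbf L^{n(N+1)+3}\sum_\rho\mathbf L^\rho\mu(W_{n,\rho})\qquad\text{in }\mathcal M^{\rm uh}_{\rm loc}.$$

*Proof.* Let $k_0\subset k$ be a countable perfect field over which $X$ is defined. Put

$$W^0=\{(a,c,\varpi)\in\mathcal O^N\times t\mathcal O\times(t+t^2\mathcal O):{\rm ac}_1(c)=1\}.$$

Write $n={\rm ord}\,c$. Let $S\subset W^0$ be the subset where some point of $X(\mathcal O)$ is congruent to $a$ modulo $c$. Its part $S_n$ with given $n$ has volume $[\pi_{n-1}(\mathcal L(X))]\,\mathbf L^{-n(N+1)-3}$.

*A tower of choices.* We construct sets $W^{i+1}\to W^i$ by adjoining coordinates in $\mathcal O$, in one of three ways. Below, $j$ and $\ell$ are positive integers. The functions $h$, $h'$ and the coefficients of $f$ are polynomials over $k_0$ in the coordinates already present.

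1. Where ${\rm ord}\,h\le jn$, adjoin $x$ with ${\rm ord}\,x=\lfloor{\rm ord}\,h/\ell\rfloor$ and ${\rm ac}_1(x)=1$.
2. Where ${\rm ord}\,h\le\min({\rm ord}\,h',jn)$, adjoin $x$ with ${\rm ord}(hx^p-h')>{\rm ord}\,h$.
3. Where ${\rm ord}\,\Delta(f)\le jn$, adjoin the entries on and above the diagonal of an upper triangular basis matrix $g$ of $\Lambda^+(f)$, with all ${\rm ac}_1(g_{ll})=1$.

Where the stated inequality fails, the new coordinates are unrestricted. There are countably many possible operations at each stage. We arrange that every operation is eventually performed, for all $m,e,r$.

Every fiber of $W^{i+1}\to W^i$ is a coset of an $\mathcal O$-submodule of finite colength $\rho_i$. In the three cases $\rho_i$ equals

$${\rm ord}\,x+1,\qquad 1,\qquad \sum_l\Bigl(1+\sum_{l'\le l}{\rm ord}\,g_{l'l'}\Bigr),$$

and it is $0$ where the inequality fails. By Proposition 4.2, the set $W^{i+1}$ and the function $\rho_i$ on it are elementary. Moreover, for some $j'$, both are invariant under changes of the coordinates by multiples of $c^{j'}$, and $\rho_i\le j'n$.

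*Claim.* For some $i$, the preimage $S^i$ of $S$ in $W^i$ is cut out by a finite boolean combination of conditions

$${\rm ord}\,h\ge\min({\rm ord}\,h',jn).\tag{7.1.1}$$

Suppose not, and enumerate the conditions (7.1.1). The transition maps are surjective. So for each $l$ there are points $w_l,w'_l\in\varprojlim W^i$ that agree on the first $l$ conditions, such that $w_l$ lies over $S$ and $w'_l$ does not. They define points $w,w'$ over a nonprincipal ultrapower $\mathcal O^*$ of $\mathcal O$.

Let $a,c,\varpi$ now denote the first coordinates of $w$, and put

$$\Omega={\rm Frac}\Bigl(\mathcal O^*\big/\bigcap_jc^j\mathcal O^*\Bigr).$$

This is a henselian marked field whose residue field $\kappa^*$ is algebraically closed. Let $F\subset\Omega$ be generated over $k_0$ by the coordinates of $w$. The operations of the first kind make $F$ a marked field. Those of the second kind make its residue field perfect. We may take $\tilde F\subset\Omega$.

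We check that $F$ is closed. Let $f$ be given over $F$, with $\Delta(f)\ne0$. After clearing denominators, an operation of the third kind supplies an invertible matrix $g$ over $F$. By Proposition 4.2(b), over $\mathcal O^*$ some lattice between $\varpi^Rg\Lambda_0$ and $g\Lambda_0$ is good.

The existence of such a lattice is a first-order property, in a ring $\mathcal O^*/\varpi^{R'}$, of the coefficients of $H_f\circ g$ divided by one of least valuation. That valuation is at most $Cjv(c)$, by Lemma 4.1(b) and Proposition 4.2(a), so these quotients come from $\mathcal O_F$. The ring $\tilde\kappa[\varpi]/\varpi^{R'}$ is an elementary subring of $\kappa^*[\varpi]/\varpi^{R'}$. Hence a good lattice exists over $\tilde F$, and $F$ is closed.

Since every $w_l$ lies over $S$, the variety $X$ has a point over $\Omega$ congruent to $a$ modulo $c$. By Corollary 5.3 it has one over $\tilde F$.

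Construct $F'\subset\Omega'$ from $w'$ in the same way. The points $w$ and $w'$ satisfy the same conditions (7.1.1), so matching their coordinates gives an isomorphism of valued fields $F\simeq F'$. It extends to an embedding $\tilde F\to\Omega'$. Thus $X$ has a point over $\Omega'$ congruent to $a'$ modulo $c'$.

It follows that, for each $j$ and almost all $l$, the equations of $X$ have a solution modulo $(c'_l)^j$ congruent to $a'_l$ modulo $c'_l$. By Greenberg's theorem, almost all $w'_l$ lie over $S$. This contradiction proves the claim.

*Volumes.* Fix $n$ and truncate at a sufficiently high level. The fibers of $W^{l+1}\to W^l$ become affine subspaces of codimension $\rho_l$. For each fiber, choose the first coordinate projection that maps it bijectively onto a coordinate space. This trivializes the family by a constructible bijection. So passing to a preimage on which $\rho_l$ is constant multiplies the volume by $\mathbf L^{-\rho_l}$.

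Let $W_{n,\rho}$ be the subset of $S^i$ where ${\rm ord}\,c=n$ and $\rho_0+\dots+\rho_{i-1}=\rho$. By the claim, $W$ is admissible, and $\mu(S_n)=\sum_\rho\mathbf L^\rho\mu(W_{n,\rho})$. ∎

(7.2) *Proof of Theorem 1.2.* By inclusion and exclusion over a finite affine open cover, we may assume that $X$ is affine. Theorem 7.1 gives

$$T\,P_X(T)=\mathbf L^3\sum_{n,\rho}\mu(W_{n,\rho})\,\mathbf L^\rho\,(\mathbf L^{N+1}T)^n .$$

The result follows from Proposition 2.3. ∎

*Remark.* We have not been able to treat $p\le(d+3)!$. The bound is used only in Steps 4 and 5 of the proof of Proposition 5.2, where it makes the roots and the covers tame. The set $W$ lies in a space whose dimension is not bounded in terms of $d$, and for this reason (ER) is assumed in all dimensions.
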